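\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\inn}{\text{ in }}
\newcommand{\calU}{\mathcal U}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calD}{\mathcal D}
\newcommand{\calX}{\mathcal X}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Slab percolation and perfect simulation]{Slab percolation and perfect simulation for the infinite random cluster, Ising and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the supercritical random cluster model on $\mZ^d$, $d\geq3$, has long range order in thick slabs with free boundary conditions, for every $q\geq1$. This was conjectured by Pisztora. We deduce a perfect simulation of the infinite Potts model with constant boundary conditions at every temperature where there is no first order transition. This set of temperatures is optimal for algorithms that read the temperature with finite precision.
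\end{abstract}

\maketitle

The random cluster model on $\mZ^d$ depends on an edge parameter $p$ and on a cluster weight $q\geq1$. It has an infinite cluster when $p$ exceeds a critical value $p_c$, and for integer $q$ a coloring of its clusters produces the Potts model. A perfect simulation of one of these models is a randomized algorithm that stops almost surely and returns an exact sample of the infinite volume measure on a given finite window. De Santis and Maffei \cite{DM} constructed one for the random cluster measure, and for the Potts model with free boundary conditions, when $p$ is close enough to $0$ or to $1$. At low temperature they use that, for $p$ near $1$, every finite region is screened by a connected set of open edges.

Our purpose is to remove the perturbative assumption on $\mZ^d$ and to treat constant boundary conditions. For these one has to decide, in finite time and without bias, which vertices of the window lie in the infinite cluster. This calls for a control of the large clusters in the whole phase $p>p_c$, and that control is the main result of the paper. In Theorem \ref{teo:slab} we prove that \emph{for all $d\geq3$, $q\geq1$ and $p>p_c$ the free measure on a thick two dimensional slab has long range order}. In other words the slab threshold equals $p_c$, as conjectured in \cite{Pisztora}. It follows (Theorem \ref{teo:unico}) that, under any boundary condition, large clusters exist and are locally unique up to an exponentially small probability.

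Here is the idea of the proof. The argument of Grimmett and Marstrand \cite{GM} for $q=1$ conditions on an explored cluster. For $q>1$ this creates a free boundary whose effect is unknown, so we work in infinite volume and avoid such conditionings. We study the least number $T(x,y)$ of closed edges on a path from $x$ to $y$ in a box of size $n$. Unlike connections, bounds on $T$ can be concatenated at arbitrary points. In Section \ref{sec:poly} we show that $T=O(\log n)$. In Section \ref{sec:gusci} we show that, from any point and at cost $o(\log n)$, one can approach any target to within $n^\alpha$, with $\alpha<1$. Iterating, $T=o(\log n)$. After a small increase of $p$ this connects points inside shells of polynomially small relative width. In Section \ref{sec:slab} we transfer this fact to a much larger free box and make its error smaller than any power, which suffices for a static renormalization.

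In Section \ref{sec:sim} we construct an algorithm that samples the random cluster measure on a window together with the trace of the infinite cluster. It stops at every $p$ outside the countable set $\calD$ of first order transitions, and no algorithm can add a point of $\calD$ to this range (Theorem \ref{teo:sim}). The last section contains the consequences for the Ising and Potts models. We do not prove the conjecture that $\calD\subset\{p_c\}$, and we do not claim that the algorithm is efficient. We also use the symmetries of $\mZ^d$, whereas \cite{DM} allows other tessellations and edge dependent parameters.

We end with the related literature. Harel and Spinka \cite{HS} showed that the edge configuration is a finitary factor of an i.i.d.\ process whenever the free and wired measures coincide. Ray and Spinka \cite{RS} showed the same for the gradient of the Potts model. These results cover free boundary conditions, but they do not identify the infinite cluster, and the ordered Potts states are not finitary factors (see \cite{RS}). For very large $q$, finite volume samplers based on contours are given in \cite{BCHPT}. The equality of the slab threshold with $p_c$ was proved for $q=1$ in \cite{GM}, with a new proof in \cite{DERST}, and for $q=2$ by Bodineau \cite{Bodineau}, with a shorter proof by Severo \cite{Severo}. The latter approach was extended to real valued spins in \cite{GKPPS}. It rests on a correlation inequality of Lebowitz which is not available for general $q$, and the general case is listed as open in \cite{HK}. For $q=1$, sharp thresholds were combined with two-arm estimates in \cite{DKT,CMT}, and \cite{CMT} also uses Hamming distances. We borrow these ideas. Proving local uniqueness after sprinkling and then renormalizing is the scheme of \cite{BT,Severo}. The bootstrap from $O(\log n)$ to $o(\log n)$ is, to our knowledge, new.

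\section{Some notation on the lattice}

Fix $d\geq2$ and a real $q\geq1$. Let $\be_1,\dots,\be_d$ be the standard basis and $\|\cdot\|$ the sup norm. Put $\La_r(x)=\{y\in\mZ^d:\|y-x\|\leq r\}$ and, for integer $n$, $\partial\La_n(x)=\{y:\|y-x\|=n\}$. We omit $x$ when $x=0$. For $Z\subset\mZ^d$ let $Z^s=Z+\La_s$, and let $E(Z)$ be the set of nearest neighbor edges with both ends in $Z$. The translate of an event $A$ by $x$ is denoted by $A(x)$.

A configuration $\omega$ is identified with its set of open edges. For $X,Y\subset Z$ let $T_Z(X,Y)$ be the least number of closed edges on a path in $Z$ from $X$ to $Y$. We write ``$X\lr Y$ in $Z$'' when $T_Z(X,Y)=0$.

Let $A$ be a nontrivial increasing event which is local, that is, depends on finitely many edges. Then $H_A(\omega)$ is the least number of edges that must be opened to bring $\omega$ into $A$, and $R_A(\omega)$ is the least number that must be closed to bring it out of $A$.

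The constants $c,C>0$ may change from line to line. They may depend on $d$, $q$ and the fixed parameters of a statement, but not on the scales.

\section{The random cluster measure}

\subsection{Definitions and standard facts}

Let $Z$ be finite, let $p\in(0,1)$, and let $\xi$ be a partition of the vertices of $Z$ having a neighbor outside $Z$. The measure $\phi^\xi_{Z,p}$ gives to $\omega\subset E(Z)$ a probability proportional to
\[
\big(p/(1-p)\big)^{|\omega|}\,q^{\mathsf k^\xi(\omega)},
\]
where $\mathsf k^\xi(\omega)$ counts the clusters after each class of $\xi$ is contracted. The free and wired partitions are denoted by $0$ and $1$. We use the same symbol for a measure and its expectation.

The following facts are in \cite[Chapters 3--5]{Grimmett}. These measures satisfy the FKG inequality and increase stochastically with $p$ and $\xi$. Given the other edges, an edge is open with probability in $[p/q,p]$. Given the edges outside $E(Z')$, the law on $E(Z')$ is $\phi^{\xi'}_{Z',p}$ for some $\xi'$ (the Markov property). As $Z\uparrow\mZ^d$ the free measures increase to a limit $\phi^0_p$ and the wired ones decrease to a limit $\phi^1_p$. Both limits have the FKG and Markov properties, are ergodic and invariant under all lattice automorphisms, and have at most one infinite cluster.

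The functions $\theta^i(p)=\phi^i_p(0\lr\infty)$, $i=0,1$, have the same critical point $p_c\in(0,1)$. The two limits coincide for $p<p_c$, and for all but countably many $p$. We abbreviate $\phi_p=\phi^0_p$. By ergodicity,
\begin{equation}\label{eq:erg}
\lim_{k\to\infty}\phi_p(\La_k\lr\infty)=1\qquad(p>p_c).
\end{equation}
By \cite{DRT},
\begin{equation}\label{eq:sub}
\phi^1_{\La_n,p}(0\lr\partial\La_n)\leq e^{-cn}\qquad(p<p_c).
\end{equation}

\subsection{Changing the parameter}

An \emph{$\eps$-sprinkling} is a random set $\gamma$, independent of $\omega$, which contains each edge independently with probability $\eps$. In the next two lemmas $\mu_t$ is either $\phi_t$ or the free measure with parameter $t$ on a fixed finite set. Inequalities of the following type go back to \cite{GP}.

\begin{lemma}\label{lem:spr}
Let $p<p'$ and $\eps=(p'-p)/q$. Let $A$ be a nontrivial local increasing event and let $k\geq0$.
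\begin{enumerate}[(a)]
\item If $\omega$ has law $\mu_p$ and $\gamma$ is an $\eps$-sprinkling, then $P(\omega\cup\gamma\in A)\leq\mu_{p'}(A)$. In particular $\eps^k\mu_p(H_A\leq k)\leq\mu_{p'}(A)$.
\item $\eps^k\mu_{p'}(R_A\leq k)\leq\mu_p(A^c)$.
\item $\mu_p(A)\leq\exp(-\eps\,\mu_{p'}(H_A))$.
\item $\mu_{p'}(A^c)\leq\exp(-\eps\,\mu_p(R_A))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking limits it is enough to work in finite volume, where
\begin{equation}\label{eq:der}
\frac{d}{dt}\mu_t(f)=\frac{\Cov_t(f,|\omega|)}{t(1-t)}.
\end{equation}
Condition on the states of some edges, and let $m_t$ be the conditional probability that another edge is open. The conditioned measure also satisfies \eqref{eq:der} and FKG, so $m_t'\geq m_t(1-m_t)/(t(1-t))\geq1/q$. Hence $m_{p'}\geq m_p+\eps$. Moreover $m_t$ is increasing in the conditioning.

Revealing the edges one at a time, we can therefore couple $(\omega,\gamma)$ with a sample $\omega'$ of $\mu_{p'}$ so that $\omega\cup\gamma\subset\omega'$. This gives (a). In the same way, if $\gamma$ is independent of $\omega'$, we can arrange that $\omega\subset\omega'\setminus\gamma$. This gives (b).

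The functions $|\omega|+H_A$ and $|\omega|-R_A$ are increasing. So, by FKG,
\[
\Cov_t(1_A,|\omega|)\geq\mu_t(A)\mu_t(H_A),\qquad
\Cov_t(1_{A^c},|\omega|)\leq-\mu_t(A^c)\mu_t(R_A).
\]
Insert these in \eqref{eq:der} and integrate. Since $H_A$ is decreasing and $R_A$ is increasing, we get (c) and (d).
\end{proof}

The next lemma replaces the BK inequality.

\begin{lemma}\label{lem:code}
Given $p<p'$ and $M>0$, there is $\delta=\delta(p,p',q,M)>0$ with the following property. If $Z$ is finite and $\mu_p(X\lr Y\inn Z)\geq1-\delta$, then
\[
\mu_{p'}(T_Z(X,Y)\geq j)\leq e^{-Mj}\qquad\text{for all integers }j\geq0.
\]
\end{lemma}

\begin{proof}
We may assume that $X\cap Y=\varnothing$ and $j\geq1$. Let $t=(p+p')/2$ and $\eps=(p'-t)/q$. Put $K=\lceil2M/\eps\rceil$ and $\delta=\eps^K/2$. By Lemma \ref{lem:spr}(b) and Menger's theorem, with $\mu_t$-probability at least $1/2$ there are $K$ edge disjoint open paths from $X$ to $Y$ in $Z$. To leave the event $A=\{T_Z(X,Y)<j\}$ one must close $j$ edges on each of them. So either $A^c=\varnothing$, or $\mu_t(R_A)\geq Kj/2$ and Lemma \ref{lem:spr}(d) gives the claim.
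\end{proof}

\subsection{Changing the boundary condition}

We need a quantitative form of the usual convexity argument for uniqueness. Put
\[
\Delta_N(t)=\max_{e\in E(\La_N)}\big(\phi^1_{\La_{3N},t}(\omega_e)-\phi^0_{\La_{3N},t}(\omega_e)\big).
\]

\begin{lemma}\label{lem:bordo}
We have $\int_0^1\Delta_N(t)\,dt\leq C/N$, and $\Delta_N(p)\to0$ if $\phi^0_p=\phi^1_p$. If $p<p'$, $n\leq N$ and $A$ is an increasing event depending on $E(\La_n)$, then
\[
\phi^0_{\La_{3N},p'}(A)\geq\phi_p(A)-\frac{Cn^d}{(p'-p)N}.
\]
\end{lemma}

\begin{proof}
If $e,f\in E(\La_N)$, an automorphism that sends $f$ to $e$ maps $\La_N$ into $\La_{3N}$. By monotonicity in the domain,
\[
\Delta_N(t)\leq\phi^1_{\La_N,t}(\omega_f)-\phi^0_{\La_N,t}(\omega_f)\qquad\text{for every }f\in E(\La_N).
\]
This gives the second claim. Let $\mathsf Z^0,\mathsf Z^1$ be the free and wired normalizing constants of $\La_N$. Summing over $f$,
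\[
|E(\La_N)|\,\Delta_N(t)\leq t(1-t)\frac{d}{dt}\log\frac{\mathsf Z^1}{\mathsf Z^0}.
\]
The first claim follows, because $q^{-|\partial\La_N|}\leq\mathsf Z^1/\mathsf Z^0\leq1$.

Choose $t\in(p,p')$ with $\Delta_N(t)\leq C/((p'-p)N)$. A monotone coupling of the free and wired measures gives
\[
\phi_p(A)\leq\phi^1_{\La_{3N},t}(A)\leq\phi^0_{\La_{3N},t}(A)+|E(\La_n)|\,\Delta_N(t),
\]
and $\phi^0_{\La_{3N},t}(A)\leq\phi^0_{\La_{3N},p'}(A)$.
\end{proof}

\section{Polynomial estimates in infinite volume}\label{sec:poly}

In this section we prepare two tools. The first turns a connection that is not too unlikely into a very likely one, at the price of enlarging its ends. The second joins long paths that arrive in the same enlarged end.

\subsection{A sharp threshold}

We use the influence theorem of Graham and Grimmett \cite[Theorem 5.1]{GG}. Let $F$ be finite, and let $\mu$ be a strictly positive measure on $\{0,1\}^F$ whose one-edge conditional probabilities are increasing in the conditioning. Let $A$ be a nontrivial increasing event. Put $v=\min_e\Var(\omega_e)$ and $I=\max_e\Cov(1_A,\omega_e)/\Var(\omega_e)$. Then, for an absolute constant $c$,
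\begin{equation}\label{eq:GG}
\sum_{e\in F}\Cov(1_A,\omega_e)\geq c\,v\,\mu(A)(1-\mu(A))\log\frac1{2I}.
\end{equation}
This applies to the marginal of $\phi_t$ on any finite set of edges, with $v\geq t(1-t)/q$. To control $I$ we compare an event with its translates, an idea taken from \cite{DRT2}.

\begin{lemma}\label{lem:soglia}
Given $p<p'$ there is $a\in(0,1]$ such that, for all large integers $\ell$ and uniformly in the finite sets $X,Y\subset Z$,
\[
\phi_p(X\lr Y\inn Z)\geq\ell^{-a}\quad\Longrightarrow\quad
\phi_{p'}(X^\ell\lr Y^\ell\inn Z^\ell)\geq1-\ell^{-a}.
\]
\end{lemma}

\begin{proof}
For $s=0,\dots,\ell$ let $A_s=\{X^s\lr Y^s\inn Z^s\}$ and $u_s(t)=\phi_t(A_s)$. This is nondecreasing in both $s$ and $t$. If the implication fails, then
\begin{equation}\label{eq:mezzo}
\ell^{-a}\leq u_s(t)\leq1-\ell^{-a}\qquad(0\leq s\leq\ell,\ p\leq t\leq p').
\end{equation}
Let $\sigma_s(t,e)\geq0$ be the covariance of $1_{A_s}$ and $\omega_e$ under $\phi_t$. Integrate \eqref{eq:der}, discard the edges outside a finite set $F$, and pass to infinite volume. This gives $u_s(t_2)-u_s(t_1)\geq\int_{t_1}^{t_2}\sum_{e\in F}\sigma_s(t,e)\,dt$. Hence $u_s'(t)\geq\sum_e\sigma_s(t,e)$ for almost every $t$, where the sum is over all edges.

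Fix such a $t\in[p,p']$ and let $r=\lfloor\sqrt\ell\rfloor$. We have $\sum_{s=r}^{\ell-r}(u_{s+r}-u_{s-r})\leq2r$. So at least $\ell/2$ values of $s\in[r,\ell-r]$ satisfy $u_{s+r}(t)-u_{s-r}(t)\leq\ell^{-1/4}$. Take one of them. Every translate of $A_s$ by a vector of $\La_r$ lies between $A_{s-r}$ and $A_{s+r}$. By translation invariance,
\[
|\sigma_s(t,e+z)-\sigma_s(t,e)|\leq\ell^{-1/4}\qquad\text{for all $e$ and all }z\in\La_r.
\]
If $\sigma_s(t,e)\geq2\ell^{-1/4}$ for some $e$, it follows that $u_s'(t)\geq|\La_r|\ell^{-1/4}\geq\ell^{1/4}$. Otherwise \eqref{eq:GG} applies with $I\leq C\ell^{-1/4}$. In both cases $u_s'\geq c\,u_s(1-u_s)\log\ell$ at $t$, with $c$ independent of $a$.

Thus the nondecreasing function $\sum_{s=0}^\ell\log(u_s/(1-u_s))$ has derivative at least $c\,\ell\log\ell$ almost everywhere in $[p,p']$. By \eqref{eq:mezzo} its increment there is at most $2a(\ell+1)\log\ell$. For $a$ small enough this is a contradiction.
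\end{proof}

\subsection{Joining long paths}

Let $D_n=\max_{x,y\in\La_n}T_{\La_{2n}}(x,y)$.

\begin{lemma}\label{lem:log}
If $p>p_c$, there is $C$ such that $\phi_p(D_n>C\log n)\leq1/n$ and $\phi_p(D_n)\leq C\log n$ for all $n\geq2$.
\end{lemma}

\begin{proof}
Fix $p_c<p_1<p_2<p$. We start with a reflection argument, as in \cite{Cerf}. For $r\geq1$, by symmetry and a union bound, there is $z\in\partial\La_r$ with first coordinate $r$ such that $\phi_{p_1}(0\lr z\inn\La_r)\geq\theta^0(p_1)/|\partial\La_r|$. By reflection and FKG,
\[
\phi_{p_1}\big(0\lr2r\be_1\inn\La_r\cup\La_r(2r\be_1)\big)\geq c\,r^{-2(d-1)}.
\]
Given $x,y\in\La_n$, go from $x$ to $y$ by changing one coordinate at a time. For each coordinate use a connection of this kind with $r\leq n$, and a single edge if parity requires it. By FKG, $\phi_{p_1}(x\lr y\inn\La_{2n})\geq n^{-C}$.

Write $T=T_{\La_{2n}}(x,y)$. Lemma \ref{lem:spr}(c) gives $\phi_{p_2}(T)\leq C\log n$. Since $R_{\{T\leq k\}}\geq k-T$, Lemma \ref{lem:spr}(d) gives $\phi_p(T>k)\leq\exp(-c(k-C\log n))$. A union bound over $x,y$ proves the first claim. The second follows, because $D_n\leq2dn$.
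\end{proof}

The following is a sprinkled substitute for the two-arm estimate proved in \cite{Cerf} for independent percolation. Given $b\in(0,1/2]$, put $\ell=\lfloor n^b\rfloor$. Let $\calJ_n$ be the event that any two vertices of $\La_\ell$ which are joined to $\partial\La_n$ by $\omega$ are joined to each other in $\La_{3n}$ by $\omega\cup\gamma$.

\begin{lemma}\label{lem:giunzione}
Let $\omega$ have law $\phi_p$ with $p>p_c$, and let $\gamma$ be an $\eps$-sprinkling with $\eps\in(0,1)$. There is $b\in(0,1/2]$ such that $P(\calJ_n^c)\leq2/\ell$ for all large $n$.
\end{lemma}

\begin{proof}
Restrict all configurations to $\La_{2n}$. Call a cluster of $\omega$ large if it has at least $n/2$ vertices. There are at most $Cn^{d-1}$ large clusters. Let $x_1,\dots,x_K$ be the points of $\La_n\cap5\ell\mZ^d$. Then $K\geq c(n/\ell)^d$, and the boxes $\La_{2\ell}(x_i)\subset\La_{2n}$ are disjoint. Let $\omega_i$ be obtained from $\omega$ by adding the edges of $\gamma$ in the first $i$ of these boxes. Let $N_i$ be the number of clusters of $\omega_i$ that contain a large cluster of $\omega$. The sequence $N_i$ is nonincreasing.

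Let $G_i$ be the translate by $x_i$ of the event $\{D_\ell\leq C\log\ell\}$ of Lemma \ref{lem:log}. Let $B_i$ be the event that $\omega\in G_i$ and that $\La_\ell(x_i)$ meets two of the clusters counted by $N_{i-1}$. On $B_i$ these two clusters can be merged by opening at most $C\log\ell$ edges of $\La_{2\ell}(x_i)$. The sprinkling in that box is independent of $(\omega,\omega_{i-1})$. Hence
\[
P(N_i<N_{i-1})\geq\eps^{C\log\ell}P(B_i)=\ell^{-C_1}P(B_i),
\]
with $C_1$ independent of $b$. Summing over $i$, we get $\sum_iP(B_i)\leq Cn^{d-1}\ell^{C_1}$.

We have $\La_n(x_i)\subset\La_{2n}\subset\La_{3n}(x_i)$. So if $\calJ_n(x_i)$ fails, then $B_i$ or $G_i^c$ occurs. Averaging over $i$ and using translation invariance,
\[
P(\calJ_n^c)\leq1/\ell+C\ell^{C_1+d}/n.
\]
It suffices to take $b=1/(C_1+d+2)$.
\end{proof}

\section{Connections in thin shells}\label{sec:gusci}

We now improve the logarithmic bound of Lemma \ref{lem:log}. First we find, at each distance $r$, one small target that can be reached cheaply.

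\begin{lemma}\label{lem:mossa}
Let $p>p_c$. There are $\alpha\in(0,1)$ and points $z_r\in\partial\La_r$, $r\geq1$, such that the variables $\tau_r=T_{\La_{2r}}(0,\La_{r^\alpha}(z_r))$ satisfy
\[
\sup_{r\geq1}\phi_p(e^{M\tau_r})<\infty\qquad\text{for every }M>0.
\]
\end{lemma}

\begin{proof}
Fix $p_c<p_1<p_2<p_3<p$. Take $a$ from Lemma \ref{lem:soglia} for $p_1<p_2$. Take $b$ from Lemma \ref{lem:giunzione} for $p_2$ and $\eps=(p_3-p_2)/q$. Put $\alpha=1-ab/d\geq3/4$. For large $r$ let $n=\lfloor r/2\rfloor$ and $\ell=\lfloor n^b\rfloor$, so that $\ell\leq r^\alpha/2$.

We can cover $\partial\La_r$ by $Cr^{(1-\alpha)(d-1)}=o(\ell^a)$ boxes of radius $r^\alpha/2$ centered on $\partial\La_r$. Since $\theta^0(p_1)>0$, one of them is joined to $0$ in $\La_r$ with $\phi_{p_1}$-probability at least $\ell^{-a}$. Let $z_r$ be its center, and put $Y=\La_{r^\alpha}(z_r)$. For small $r$ choose $z_r$ arbitrarily. By Lemma \ref{lem:soglia},
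\[
\phi_{p_2}(\La_\ell\lr Y\inn\La_{2r})\geq1-\ell^{-a}.
\]
A path realizing this event meets $\partial\La_n$, because $Y\cap\La_n=\varnothing$. Let $k\leq\ell$. If in addition $\La_k\lr\infty$ and $\calJ_n$ occurs, then $\omega\cup\gamma$ joins $\La_k$ to $Y$ in $\La_{2r}$. By Lemma \ref{lem:spr}(a),
\[
\phi_{p_3}(\La_k\lr Y\inn\La_{2r})\geq\phi_{p_2}(\La_k\lr\infty)-3\ell^{-a}.
\]
Given $M$, take $\delta$ from Lemma \ref{lem:code} for $p_3<p$ and $M+1$. By \eqref{eq:erg} we can fix $k$ so that the right hand side exceeds $1-\delta$ for all large $r$. Since $\tau_r\leq dk+T_{\La_{2r}}(\La_k,Y)$, for these $r$ we get
\[
\phi_p(\tau_r\geq dk+j)\leq e^{-(M+1)j}\qquad(j\geq0).
\]
The finitely many remaining variables $\tau_r$ are bounded.
\end{proof}

It is essential for the next step that $\alpha$ does not depend on $M$.

\begin{prop}\label{prp:subpol}
If $p>p_c$, then $\min_{x\in\La_n}\phi_p(0\lr x\inn\La_{3dn})\geq n^{-o(1)}$ as $n\to\infty$.
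\end{prop}

\begin{proof}
Apply Lemma \ref{lem:mossa} at some $p_1\in(p_c,p)$. Let $\tau_n^*$ be the maximum of
\[
T_{\La_{2r}(y)}\big(y,\La_{r^\alpha}(y+gz_r)\big)
\]
over $y\in\La_{3dn}$, $1\leq r\leq n$, and the lattice automorphisms $g$ that fix $0$. There are at most $Cn^{d+1}$ of these variables, and each has the law of some $\tau_r$. By Jensen's inequality,
\[
M\phi_{p_1}(\tau_n^*)\leq\log\Big(Cn^{d+1}\sup_r\phi_{p_1}(e^{M\tau_r})\Big).
\]
Since $M$ is arbitrary, $\phi_{p_1}(\tau_n^*)=o(\log n)$.

Let $V_n=\max_{x\in\La_n}T_{\La_{3dn}}(x,0)$ and $n'=\lfloor2dn^\alpha\rfloor+1$. We claim that, whenever $n'\leq n$, every configuration satisfies
\begin{equation}\label{eq:ric}
V_n\leq2d\,\tau_n^*+V_{n'}.
\end{equation}
Start at $x=(x_1,\dots,x_d)\in\La_n$. For $i=1,\dots,d$ let $r=\lfloor|x_i|/2\rfloor$, and do nothing if $r=0$. Otherwise choose $g$ so that the $i$-th coordinate of $gz_r$ is $-r\operatorname{sign}(x_i)$. Let $g'$ be $g$ followed by the change of sign of all the other coordinates. Then
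\[
gz_r+g'z_r=-2r\operatorname{sign}(x_i)\be_i.
\]
From the current position $y$, follow an optimal path in $\La_{2r}(y)$ to $\La_{r^\alpha}(y+gz_r)$. From its endpoint do the same with $g'$.

In total we make at most $2d$ moves, and each stays within distance $2r\leq n$ of its starting point. So we never leave $\La_{3dn}$, and each move uses at most $\tau_n^*$ closed edges. The intended displacements would bring $x$ into $\La_1$, and each move has an error of at most $n^\alpha$. Hence we end in $\La_{n'}$, which proves \eqref{eq:ric}.

The number $\lambda=\limsup_n\phi_{p_1}(V_n)/\log n$ is finite by Lemma \ref{lem:log}. By \eqref{eq:ric} it satisfies $\lambda\leq\alpha\lambda$, so $\lambda=0$. Let $\eps=(p-p_1)/q$. Markov's inequality and Lemma \ref{lem:spr}(a) now give, for all $x\in\La_n$,
\[
\phi_p(0\lr x\inn\La_{3dn})\geq\tfrac12\,\eps^{2\phi_{p_1}(V_n)}=n^{-o(1)}.\qedhere
\]
\end{proof}

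Lemma \ref{lem:soglia} now applies to every pair of points. Its error is polynomially small, so we can concatenate polynomially many connections.

\begin{prop}\label{prp:guscio}
Let $p>p_c$. There is $\kappa\in(0,1)$ such that the shells $S_m=\partial\La_m+\La_{m^{1-\kappa}}$ satisfy
\[
\lim_{k\to\infty}\ \liminf_{m\to\infty}\ \min_{x,y\in\partial\La_m}\phi_p\big(\La_k(x)\lr\La_k(y)\inn S_m\big)=1.
\]
\end{prop}

\begin{proof}
Fix $p_c<p_1<p_2<p$. Take $a$ from Lemma \ref{lem:soglia} for $p_1<p_2$. Take $b$ from Lemma \ref{lem:giunzione} for $p_2$ and $\eps=(p-p_2)/q$. Put $\kappa=ab/8$, $n=\lfloor m^{1-2\kappa}\rfloor$ and $\ell=\lfloor n^b\rfloor$. Fix $k$ and let $m$ be large.

Choose points $x=y_0,y_1,\dots,y_K=y$ of $\partial\La_m$, with repetitions allowed, such that $K$ is even, $2\leq K\leq Cm/n$ and $\|y_i-y_{i+1}\|\leq n$. Let $x_i=y_i$ for even $i$, and $x_i=y_i+3n\be_1$ for odd $i$. Then $2n\leq\|x_i-x_{i+1}\|\leq4n$. By Proposition \ref{prp:subpol} at $p_1$ and Lemma \ref{lem:soglia},
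\[
\phi_{p_2}\big(\La_\ell(x_i)\lr\La_\ell(x_{i+1})\inn\La_{13dn}(x_i)\big)\geq1-\ell^{-a}.
\]
A path realizing this event meets both $\partial\La_n(x_i)$ and $\partial\La_n(x_{i+1})$.

Suppose that these $K$ paths exist, that all the events $\calJ_n(x_i)$ occur, and that $\La_k(x)$ and $\La_k(y)$ are joined to infinity. Then $\omega\cup\gamma$ joins $\La_k(x)$ to $\La_k(y)$ within distance $(13d+3)n\leq m^{1-\kappa}$ of $\partial\La_m$. By Lemma \ref{lem:spr}(a), the probability in the statement is at least
\[
1-3(K+1)\ell^{-a}-2\phi_{p_2}(\La_k\not\lr\infty).
\]
Finally $K\ell^{-a}\leq Cm^{2\kappa-ab/2}\to0$, and we conclude by \eqref{eq:erg}.
\end{proof}

\section{Slab percolation in the whole supercritical phase}\label{sec:slab}

Let $\calU_n$ be the event that
\begin{enumerate}[\indent(i)]
\item $\La_n\lr\partial\La_{8n}$, and
\item any two vertices of $\La_{2n}$ which are joined to $\partial\La_{4n}$ are joined to each other in $\La_{8n}$.
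\end{enumerate}
For a pair $(\omega,\gamma)$ define $\calU_n^+$ in the same way, except that the last connection in (ii) may use $\omega\cup\gamma$.

If $\|x-y\|\leq n$, a path realizing (i) for $\calU_n(y)$ starts in $\La_{2n}(x)$ and leaves $\La_{4n}(x)$. Therefore, on $\calU_n(x)\cap\calU_n(y)$, the paths realizing (i) at $x$ and at $y$ are joined in $\La_{8n}(x)$. The same holds for $\calU_n^+$ and $\omega\cup\gamma$. We call this the \emph{gluing property}.

\subsection{Passing to finite volume}

\begin{prop}\label{prp:finito}
Let $p>p_c$, $\eps\in(0,1)$ and $N=L^{d+1}$. Let $\omega$ have law $\phi^\xi_{\La_{5N},p}$ and let $\gamma$ be an $\eps$-sprinkling. Then, uniformly in $\xi$,
\[
\lim_{L\to\infty}P\big(\calU_L^+(x)\text{ occurs for all }x\in\La_N\big)=1.
\]
\end{prop}

\begin{proof}
Call a quantity negligible if it decays faster than every power of $L$. Fix $p_c<p_1<p_2<p_3<p$. Our event is increasing in $\gamma$, so we may assume that $\eps\leq(p-p_3)/q$. Take $\kappa$ from Proposition \ref{prp:guscio} at $p_1$, and put $\eta=\kappa/(2\log(1/\eps))$. Consider the increasing event
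\[
G=\big\{T_{S_m}(x,y)\leq\eta\log L\text{ for all }2L\leq m\leq6L\text{ and }x,y\in\partial\La_m\big\}.
\]
For large $L$ these shells lie in $\La_{7L}$. By Lemma \ref{lem:bordo}, the probabilities in Proposition \ref{prp:guscio} decrease by at most $C/L$ when $\phi_{p_1}$ is replaced by $\phi^0_{\La_{3N},p_2}$. So we can apply Lemma \ref{lem:code} to the free measures on $\La_{3N}$. For every $M$ it gives a $k$ such that, for all large $L$ and all $m,x,y$ as above,
\[
\phi^0_{\La_{3N},p_3}\big(T_{S_m}(x,y)\geq2dk+j\big)\leq e^{-Mj}\qquad(j\geq0).
\]
By a union bound, $\phi^0_{\La_{3N},p_3}(G^c)\leq C(M)L^{2d-M\eta}$. Since $M$ is arbitrary, this probability is negligible.

Fix $\omega\in G$. Two given points of $\partial\La_m$ are joined in $S_m$ by $\omega\cup\gamma$ with probability at least $\eps^{\eta\log L}=L^{-\kappa/2}$. Disjoint shells give independent trials, and each of the intervals $[2L,4L]$ and $[5L,6L]$ contains $cL^\kappa$ values of $m$ with disjoint shells. We draw two consequences.

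First, a path from $\La_{2L}$ to $\partial\La_{4L}$ meets $\partial\La_m$ for every $m\in[2L,4L]$. So, given any $\omega\in G$, condition (ii) of $\calU_L^+$ fails with probability at most $CL^{2d}\exp(-cL^{\kappa/2})$.

Second, except with probability $\exp(-cL^{\kappa/2})$, the configuration $\omega\cup\gamma$ joins $m\be_1$ to $-m\be_1$ in $S_m$ for some $m\in[5L,6L]$. It then belongs to the increasing event
\[
G'=\{\La_L(5L\be_1)\lr\partial\La_{8L}(5L\be_1)\},
\]
which is a translate of (i). By Lemma \ref{lem:spr}(a), $G'$ fails with negligible probability under $\phi^0_{\La_{3N},p}$.

For $x\in\La_{2N}$, the restriction of $\phi^\xi_{\La_{5N},p}$ to $\La_{3N}(x)$ dominates the free measure on that box. Hence $G(x)\cap G'(x)$ fails with negligible probability, uniformly in $x$ and $\xi$. Since $N$ is a power of $L$, a union bound over $x$ completes the proof.
\end{proof}

\subsection{Renormalization}

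From here the arguments are classical; see \cite{Pisztora,Severo}. We identify $\mZ^2$ with the first coordinate plane. A $*$-path in $\mZ^2$ is a self-avoiding path whose steps have sup norm one.

\begin{theorem}\label{teo:slab}
Let $d\geq3$, $q\geq1$ and $p>p_c$. There are an integer $h$ and $c>0$ such that the slabs $Q_n=([-n,n]^2\times[-h,h]^{d-2})\cap\mZ^d$ satisfy
\[
\phi^0_{Q_n,p}(x\lr y)\geq c\qquad\text{for all }n\geq h\text{ and }x,y\in Q_n.
\]
\end{theorem}

\begin{proof}
Let $p_1\in(p_c,p)$ and $\eps=(p-p_1)/q$, and let $\delta$ be a small absolute constant. Fix $L$ large, so that the probability in Proposition \ref{prp:finito}, for $p_1$ and $\eps$, is at least $1-\delta$ for all $\xi$. Put $N=L^{d+1}$ and $h=5N$. Let $\omega$ have law $\phi^0_{Q_n,p_1}$ and let $\gamma$ be an $\eps$-sprinkling.

The sites $v\in\mZ^2$ with $\La_{5N}(Nv)\subset Q_n$ form a square $\Gamma$. Call $v\in\Gamma$ good if $\calU_L^+(x)$ occurs for all $x\in\La_N(Nv)$, and bad otherwise. Distinct sites that are congruent modulo $11$ have disjoint boxes $\La_{5N}(Nv)$. By the Markov property, any $j$ given sites are all bad with probability at most $\delta^{j/121}$.

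Suppose that $v,w\in\Gamma$ are not joined in $\Gamma$ by a path of good sites. By planar duality, for some $j\geq1$ there is a $*$-path of $j$ bad sites starting within distance $j$ of $v$ or of $w$. For $\delta$ small this has probability at most
\[
\sum_{j\geq1}2(2j+1)^2\,8^j\,\delta^{j/121}\leq\frac12.
\]
The gluing property and Lemma \ref{lem:spr}(a) give $\phi^0_{Q_n,p}(\La_L(Nv)\lr\La_L(Nw))\geq1/2$.

Given $x,y\in Q_n$, choose $v,w\in\Gamma$ with $\|x-Nv\|\leq6N$ and $\|y-Nw\|\leq6N$. All the edges of $Q_n$ in $\La_{7N}(x)$ and in $\La_{7N}(y)$ are open with probability at least $(p/q)^{CN^d}$. The FKG inequality concludes the proof.
\end{proof}

Define
\[
\psi_n(p)=\max_\xi\phi^\xi_{\La_{10n},p}(\calU_n^c).
\]

\begin{theorem}\label{teo:unico}
Let $d\geq2$, $q\geq1$ and $p>p_c$. Then $\psi_n(p)\leq Ce^{-cn}$ for all $n\geq1$.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. The case $d=2$ is known. Indeed, the failure of $\calU_n$ forces a dual open path of diameter at least $n$ in $\La_{8n}$. The dual model is subcritical by \cite{BD}, so \eqref{eq:sub} applies to it.

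Let $d\geq3$ and take $h$ from Theorem \ref{teo:slab}. For $m>2h$ the shell $O_m=\La_m\setminus\La_{m-2h-1}$ is the union of $2d$ plates congruent to $[-m,m]^{d-1}\times[-h,h]$. Two points of a plate that differ in at most one of its long coordinates lie in a copy of $Q_m$ contained in the plate. Any two plates meet, or both meet a third one. Hence Theorem \ref{teo:slab} and FKG give $c_1>0$, independent of $m$, such that
\[
\phi^0_{O_m,p}(u\lr v)\geq c_1\qquad(u,v\in O_m).
\]

Let $m_i=2n+i(2h+1)$ for $0\leq i\leq K=\lfloor2n/(2h+1)\rfloor$, and fix $x,y\in\La_{2n}$. For $1\leq i\leq K$, condition on the edges having at least one end in $\La_{m_{i-1}}$. Suppose that these edges join both $x$ and $y$ to $O_{m_i}$. The conditional law on $E(O_{m_i})$ dominates the free measure, so the two arrival points are joined in $O_{m_i}$ with conditional probability at least $c_1$. Therefore (ii) fails with probability at most $|\La_{2n}|^2(1-c_1)^K$.

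For (i), consider the disjoint slabs $Q_{8n}+j(2h+1)\be_3$ with $0\leq j\leq n/(2h+1)$. Given the others, each of them contains an open path from $\La_n$ to $\partial\La_{8n}$ with probability at least $c$. So (i) also fails with exponentially small probability.
\end{proof}

\section{Perfect simulation of the random cluster measure and of its infinite cluster}\label{sec:sim}

The algorithm knows neither $p_c$ nor the constants of Theorem \ref{teo:unico}. It uses instead the following bound, which holds for every $p$ and whose right hand side can be computed. For $p>p_c$ it also shows that the radius of a finite cluster has an exponential tail.

\begin{prop}\label{prp:cert}
For all $p\in(0,1)$, $n\geq1$ and $i\in\{0,1\}$,
\[
\phi^i_p(\text{some finite cluster meets both }\La_{2n}\text{ and }\partial\La_{4n})\leq32\,\psi_n(p)^{1/441}.
\]
\end{prop}

\begin{proof}
Let $\zeta=\psi_n(p)^{1/441}$. We may assume that $\zeta\leq1/16$. Call $v\in\mZ^2$ good if $\calU_n(nv)$ occurs. By the Markov property, applied to a class modulo $21$, any $j$ given sites are all bad with probability at most $\zeta^j$.

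Suppose that $0$ lies on an infinite path of good sites. By the gluing property and (ii), every cluster meeting $\La_{2n}$ and $\partial\La_{4n}$ is then infinite. Otherwise $0$ is bad or is surrounded by a $*$-circuit of bad sites. This has probability at most $\sum_{j\geq1}j(8\zeta)^j\leq32\zeta$.
\end{proof}

It is enough to consider windows $W=\La_w$ with integer $w\geq1$. The \emph{pattern} $\Xi(\omega)$ consists of the restriction of $\omega$ to $E(W)$, the set of vertices of $W$ whose cluster is infinite, and the partition of the other vertices of $W$ into clusters. It takes values in a finite set $\calX$. Let $\pi_p$ be its law under $\phi^1_p$.

Let $\calD$ be the set of those $p$ for which $\phi^0_p\neq\phi^1_p$, together with $p_c$ if $\theta^1(p_c)>0$. We call its elements \emph{first order transitions}. They form an at most countable subset of $[p_c,1)$.

An algorithm receives $W$ and independent fair bits. It accesses $p$ by reading successive terms of a sequence of open rational intervals that contain $p$ and shrink to it. If $q$ is irrational, it is accessed through a fixed sequence of the same kind. The algorithm \emph{succeeds at $p$} if, for every $W$ and every such sequence for $p$, it stops almost surely and its output has law $\pi_p$.

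\begin{theorem}\label{teo:sim}
Let $d\geq2$ and $q\geq1$.
\begin{enumerate}[(a)]
\item There is an algorithm that succeeds at every $p\in(0,1)\setminus\calD$.
\item For Lebesgue almost every $p$ and all $r\geq2$, the probability that this algorithm examines a box larger than $\La_r$ is at most $C(p,W)(\log r)^{d+2}/r$.
\item No algorithm with the property in (a) stops almost surely at a point of $\calD$, even for $W=\La_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) For $n\geq w$ define $\Xi_n$ like $\Xi$, but treat a cluster as infinite when it meets $\partial\La_{4n}$. Then $\Xi_n$ depends only on $E(\La_{4n})$. It equals $\Xi$ unless a finite cluster meets both $W$ and $\partial\La_{4n}$. For $N\geq4n$ let $\pi^{n,N}$ be the law of $\Xi_n$ under $\phi^0_{\La_{3N},p}$, and put
\[
\rho_{n,N}=|E(\La_{4n})|\,\Delta_N(p)+\min\big\{32\,\psi_n(p)^{1/441},\ \phi^1_{\La_{4n},p}(W\lr\partial\La_{4n})\big\}.
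\]
On $\La_{3N}$ the measure $\phi^1_p$ lies between the free and the wired measure. So a monotone coupling and Proposition \ref{prp:cert} give
\begin{equation}\label{eq:errore}
|\pi_p(x)-\pi^{n,N}(x)|\leq\rho_{n,N}\qquad(x\in\calX).
\end{equation}
Both $\pi^{n,N}$ and $\rho_{n,N}$ can be computed to any precision by a finite enumeration inside $\La_{3N}$. The algorithm is the following.

\begin{enumerate}[\indent Step 1:]
\item Let $u$ be uniform on $[0,1]$, with its binary digits generated when needed. Let $N$ be the least power of $2$ with $N\geq4w$. Set $\lambda(x)=0$ for all $x\in\calX$.
\item For each $x$ compute a rational number $\lambda'(x)$ such that
\[
0\leq\max_{w\leq n\leq N/4}\big(\pi^{n,N}(x)-\rho_{n,N}\big)-\lambda'(x)\leq1/N.
\]
\item For each $x$ with $\lambda'(x)>\lambda(x)$, assign to $x$ the leftmost unassigned subinterval of $[0,1]$ of length $\lambda'(x)-\lambda(x)$, and replace $\lambda(x)$ by $\lambda'(x)$.
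\item If $u$ lies in an interval assigned to some $x$, return $x$. Otherwise double $N$ and go to Step 2.
\end{enumerate}

The test in Step 4 almost surely needs only finitely many digits of $u$. By \eqref{eq:errore} we always have $\lambda(x)\leq\pi_p(x)$, so Step 3 can be carried out. Again by \eqref{eq:errore}, after the round with a given $N$ the unassigned length is at most
\begin{equation}\label{eq:resto}
|\calX|\Big(2\min_{w\leq n\leq N/4}\rho_{n,N}+1/N\Big).
\end{equation}

Let $p\notin\calD$. By Lemma \ref{lem:bordo}, the first term of $\rho_{n,N}$ tends to $0$ as $N\to\infty$ with $n$ fixed. The second term tends to $0$ as $n\to\infty$. For $p>p_c$ this is Theorem \ref{teo:unico}. For $p\leq p_c$ it holds because $\phi^1_{\La_{4n},p}(W\lr\partial\La_{4n})\to\phi^1_p(W\lr\infty)=0$. So \eqref{eq:resto} tends to $0$. The algorithm therefore stops almost surely, and it returns $x$ with probability $\lim\lambda(x)=\pi_p(x)$.

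(b) By Lemma \ref{lem:bordo}, the function $\sum_{j\geq1}j^{-2}2^j\Delta_{2^j}$ is integrable. So for almost every $p$ we have $\Delta_N(p)\leq C(\log N)^2/N$ along the powers of $2$. Let $p\neq p_c$ be such a point and take $n=\lceil C'\log N\rceil$ with $C'$ large. By Theorem \ref{teo:unico} or \eqref{eq:sub}, the quantity \eqref{eq:resto} is at most $C(\log N)^{d+2}/N$. It bounds the probability of going beyond $\La_{3N}$.

(c) Suppose that such an algorithm stops almost surely at $p$, for $W=\La_1$ and some sequence of intervals. Let $\pi$ be the law of its output. Given $\delta>0$, there is $k$ such that it reads only the first $k$ intervals with probability at least $1-\delta$. For every $t$ close to $p$ these intervals also begin an admissible sequence for $t$. If moreover $t\notin\calD$, it follows that $\pi_t$ is within $\delta$ of $\pi$ in total variation. Thus $\pi_t\to\pi$ as $t\to p$ outside $\calD$.

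This is impossible for $p\in\calD$. Indeed, for $s<p<t$ with $s,t\notin\calD$,
\[
\phi^1_s(\omega_e)\leq\phi^0_p(\omega_e)\leq\phi^1_p(\omega_e)\leq\phi^1_t(\omega_e).
\]
The middle inequality is strict when $\phi^0_p\neq\phi^1_p$, since stochastically ordered measures with equal one-edge marginals coincide. In the remaining case $p=p_c$, and $\theta^1(s)=0<\theta^1(p_c)\leq\theta^1(t)$. Both the edge density and $\theta^1$ are probabilities of events determined by the pattern, so $\pi_t$ has no limit.
\end{proof}

At the points of $\calD$ above $p_c$, if there are any, one more input is enough. Suppose that the algorithm can also read the edge density $\phi^i_p(\omega_e)$. Define $\pi^{n,N}$ using $\phi^i_{\La_{3N},p}$, and replace the first term of $\rho_{n,N}$ by $\sum_{e\in E(\La_{4n})}|\phi^i_{\La_{3N},p}(\omega_e)-\phi^i_p(\omega_e)|$. The proof of (a) then gives an exact sample of the pattern under $\phi^i_p$ for every $p\neq p_c$.

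\section{Consequences for the Ising and Potts models}

Let $q\geq2$ be an integer and let $p=1-e^{-\beta}$. The infinite Potts measure $\mu^1_\beta$ with constant boundary condition $1$ is obtained from $\phi^1_p$ by giving the color $1$ to the infinite cluster, and independent uniform colors to the finite ones. The free measure $\mu^0_\beta$ is obtained from $\phi^0_p$ by giving independent uniform colors to all clusters. See \cite[Theorem 4.91]{Grimmett}.

\begin{corollary}
Let $d\geq2$. There is an algorithm which, for every $\beta>0$ with $1-e^{-\beta}\notin\calD$, stops almost surely and returns an exact sample of $\mu^1_\beta$ on any given finite window. The same holds for $\mu^0_\beta$. In the case of $\mu^1_\beta$, no algorithm does this on a strictly larger set of temperatures.
\end{corollary}

\begin{proof}
Sample the pattern by Theorem \ref{teo:sim}(a) and color it as described above. For $\mu^0_\beta$ we use that $\phi^0_p=\phi^1_p$ and that there is at most one infinite cluster.

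For an edge $e=\{x,y\}$ the coupling gives
\[
\mu^1_\beta(\sigma_x=\sigma_y)=\frac{\phi^1_p(\omega_e)}{p},\qquad
\mu^1_\beta(\sigma_0=1)=\frac1q+\Big(1-\frac1q\Big)\theta^1(p).
\]
One of these quantities jumps at each point of $\calD$, so the proof of Theorem \ref{teo:sim}(c) applies.
\end{proof}

For the Ising model $\calD$ is empty \cite{ADS,Raoufi}, so the algorithm samples the plus state at every temperature and in every dimension. For $q\geq3$ and $d\geq3$, where Theorem \ref{teo:slab} is needed, it samples the ordered states at all temperatures outside the at most countable set of first order transitions.

\end{document}
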